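\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Con}[Thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\def\e{\varepsilon}
\def\p{\partial}
\def\R{\mathbb R}
\def\W{\mathcal W}
\def\M{\mathcal M}
\def\cC{\mathcal C}
\def\fs{\mathfrak s}
\def\fh{\mathfrak h}
\def\id{\mathrm{id}}
\def\Int{\operatorname{int}}
\def\Ast{A_{\textup{stat}}}

\title{Totally invisible parts of attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Milnor attractor collects the limit points of almost all orbits. The statistical attractor keeps only the points near which orbits spend a positive fraction of time. Ilyashenko asked whether such notions of attractor agree for generic dynamical systems.

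We show that for flows they do not. On every closed connected manifold of sufficiently high dimension there is a non-empty open set of $C^l$ vector fields, $12\le l\le\infty$, whose statistical attractor lies in a prescribed small ball, while the Milnor attractor comes within a prescribed distance of every point of the manifold. So a large part of the Milnor attractor may have rate of invisibility exactly zero, for all systems in an open set.

The proof uses a map that simulates itself on a smaller scale and corrects the errors caused by any small perturbation.

\textbf{keywords:} Milnor attractor, statistical attractor, invisibility, renormalization, self-simulation
\end{abstract}

\section{Introduction}

One may describe the fate of typical orbits by the places to which they return, or by the places where they spend their time. The first point of view gives the Milnor attractor $A_M$~\cite{Mil}, the second gives the statistical attractor $\Ast\subset A_M$~\cite{AAIS}. The two sets can differ. An orbit that winds onto a homoclinic loop accumulates on the whole loop, but spends almost all its time near the saddle. The same happens in Bowen's heteroclinic example~\cite{Tak}, and Kleptsyn~\cite{Kl} separated $\Ast$ from the still smaller minimal attractor. These examples are degenerate. Ilyashenko's coincidence problem asks whether the different attractors agree for \emph{generic} systems, see~\cite{Il} and \cite[Problem 1.1]{FHKO}. The Milnor and statistical attractors do agree for generic skew products of several kinds with circle fibers~\cite{Ok,OS} and for generic continuous interval maps~\cite{FHKO}.

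Ilyashenko and Negut~\cite{IN} found a quantitative substitute for non-coincidence: open sets of systems in which a large part of the attractor is visited with frequency at most $2^{-n}$. Thurston asked whether this rate could be lowered to a tower of exponentials, and Ilyashenko and Volk~\cite{IV} reached $2^{-n^k}$. In these examples the frequency is tiny but positive, and the invisible part still belongs to $\Ast$.

Here we obtain frequency zero for an open set of flows. This answers the coincidence problem for flows in the negative. Note that the sets of maps with exotic wandering domains found in Newhouse regions~\cite{CV,KS} are not shown to be open, and that the locally generic instability of Milnor attractors~\cite{Sh} comes from sinks, which belong to both attractors.

Our return map $F$ runs a long program. A tiny box carried through the program comes back to itself, and an iterate of its return map is again almost $F$. The program is arranged so that the effects of any perturbation of $F$ cancel. Hence renormalization sends a ball around $F$ into itself, and every map of the ball contains an infinite cascade of its own copies. An orbit visits a marked region each time it descends one level of the cascade. On the other hand, each level divides the frequency of such visits by at least two.

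Several ideas are borrowed. Self-simulation with error correction is due to G\'acs~\cite{Ga}, see also~\cite{DRS}. Cancelling an unknown error by repeating it in different frames is the principle of dynamical decoupling~\cite{VK,KV}. Turaev~\cite{Tu} showed that renormalized iterates can approximate arbitrary maps. We do not use theorems from these papers.

\section{Main Theorem}\label{sec:main}

Let $X$ be a vector field on a closed Riemannian manifold $\M$. ``Almost every'' refers to the volume.

\begin{Def}
The \emph{Milnor attractor} $A_M(X)$ is the smallest closed set that contains the $\omega$-limit sets of almost all points. The \emph{statistical attractor} $\Ast(X)$ is the smallest closed set such that, for each of its neighborhoods and almost every orbit, the fraction of the time interval $[0,T]$ spent in this neighborhood tends to $1$ as $T\to\infty$.
\end{Def}

\begin{Def}
An open set is \emph{totally invisible} if for almost every orbit the fraction of time spent in it tends to $0$.
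\end{Def}

This is $\e$-invisibility~\cite{IN,IV} with $\e=0$.

\begin{Thm}\label{thm:main}
There is a number $d_0$ with the following property. Let $\M$ be a closed connected manifold of dimension at least $d_0$, let $B\subset\M$ be an open ball, and let $\alpha>0$. Then there is a $C^\infty$ vector field on $\M$ such that for every $X$ sufficiently $C^{12}$-close to it
\[
\Ast(X)\subset B,\qquad A_M(X)\ \text{is $\alpha$-dense in }\M .
\]
In particular, the set $R=\M\setminus\overline B$ is totally invisible.
\end{Thm}

\begin{Rem}
The conclusion holds for every field in the neighborhood, so it cannot be avoided by passing to a residual or a prevalent set. We estimate neither $d_0$ nor the size of the neighborhood.
\end{Rem}

Continuous time is used at one place: singular points allow the return map to be discontinuous. Our proof does not give the following statement.

\begin{Con}
The analogue of Theorem~\ref{thm:main} holds for diffeomorphisms.
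\end{Con}

We now state the result about return maps from which Theorem~\ref{thm:main} is deduced in Section~\ref{sec:flow}. Write $x=(\theta,y)\in\R\times\R^{d-1}$. Let $|\cdot|$ be the maximum norm, and let $\rho$ be the reflection in the last coordinate. Put
\begin{gather*}
\Pi=[-29,9]\times[-9,9]^{d-1},\quad \Pi_\pm=\Pi\cap\{\pm\theta\ge1\},\quad \Pi_0=\Pi\cap\{|\theta|<1\},\\
Z=[-10,10]^d,\qquad Z'=[-7,7]^d,\qquad Q=Z\cap\{\tfrac12\le|\theta|\le2\}.
\end{gather*}
Let $B_\pm$ be the Euclidean unit balls around $p_\pm=(\pm5,0)$, and let $V=\{|x-(8,0)|\le\frac12\}$. Throughout the paper $r=10$.

\begin{Def}\label{def:ball}
Let $F$ be a diffeomorphism of $\R^d$. The \emph{ball} $\mathcal B(F,\delta)$ consists of the partially defined Borel maps $f\colon\Pi\to\Pi$ such that

1) $f=F\circ(\id+v)$ on $\Pi_+\cup\Pi_-$, where $\|v\|_{C^r}\le\delta$;

2) for $x\in\Pi_0$, the point $f(x)$ is either undefined or lies in $F(Q)$;

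3) preimages of null sets are null.
\end{Def}

\begin{Thm}\label{thm:map}
There exist $d$, $\delta>0$ and a $C^\infty$ diffeomorphism $F$ of $\R^d$, equal to $\rho$ outside a compact set, such that $F(\Pi\cup Z)\subset\Int\Pi$ and every $f\in\mathcal B(F,\delta)$ has the following properties.

A) Almost every orbit either terminates or visits $\Pi_+$ with zero frequency.

B) The orbit of every point of $V$ visits $B_+$ infinitely many times.
\end{Thm}

The construction depends on integers $k,b,d,m$, chosen in this order, with $b\ge20$. It also depends on a large power of two $n$, chosen last. We set
\[
N=n^2,\qquad \eta=n^{-b},\qquad \delta=n^{-m},\qquad [n]=\{0,\dots,n-1\}.
\]
An object is \emph{fixed} if it does not depend on $n$. Constants in $O(\cdot)$ are fixed. \emph{The letter $C$ denotes exponents that do not depend on $b,d,m$, and $C'$ denotes exponents that do not depend on $m$.}

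\section{Cancellation of errors}\label{sec:alg}

This section is algebraic and does not involve $n$.

\subsection{Designs}

Let $\fs$ be the space of fields $(v_0+v_1x+v_2x^2)\p$ on the line. Put
\[
T_c(x)=x+c,\qquad H_a(x)=ax,\qquad M_c(x)=x/(1-cx).
\]
A \emph{M\"obius map} of a box in $\R^d$ acts on each coordinate by a fractional linear function that has no pole on the box. Let $\W$ be the class of smooth fields $v$ with $\p_i^3v_i=0$ for all $i$. Let $\fh\subset\W$ consist of the fields in which, moreover, each $v_i$ depends on $x_i$ only. The pull-back $\gamma^*v=(D\gamma)^{-1}v\circ\gamma$ by a M\"obius map preserves $\W$ and $\fh$, and does not mix the components.

\begin{Lem}\label{lem:design}
Let $I$ be a compact interval.

a) Every rational linear operator on $\fs$ equals $\sum\gamma_j^*$ for some $54$ rational M\"obius maps $\gamma_j\colon I\to I$.

b) There are six increasing and six decreasing M\"obius maps of $I$ with $\sum\gamma_j^*=-1$ on $\fs$, whose images are disjoint from each other and from $I$.
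\end{Lem}

\begin{proof}
For $\gamma=p+\e M_c$ and $v\in\fs$ we have
\begin{equation}\label{eq:pull}
\gamma^*v=(1-cx)^2\Big(\frac{v(p)}\e+v'(p)M_c+\frac\e2v''M_c^2\Big).
\end{equation}
Take three small rational values of $c$. With three values of $p$ for each of them, the operators $v\mapsto v(p)(1-cx)^2$ form a basis of $\operatorname{End}\fs$.

a) Take rational points $p\in\Int I$. For each of the nine pairs $(p,c)$ let $\e$ run over $a,a,-2a,a',a',-2a'$. The last terms in~\eqref{eq:pull} cancel, and the middle ones do not depend on $a,a'$. The first ones have total coefficient $\frac32(1/a+1/a')$, which takes any rational value for arbitrarily small rational $a,a'$.

b) For each $c$ take four points $p$ in arithmetic progression, all twelve distinct and outside $I$. Put $\e_j=\e/z_j$ and multiply the required equation by $\e$. At $\e=0$ it becomes $\sum z_jv(p_j)(1-c_jx)^2=0$. This is a linear system of full rank in $z$. It has the solution formed by three copies of $(1,-3,3,-1)$. The implicit function theorem gives a nearby solution for small $\e>0$.
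\end{proof}

A \emph{design} on a cube is a finite list of M\"obius maps, containing the identity, such that $\sum\gamma^*=0$ on $\W$. Add the identity to a list with $\sum\gamma_j^*=-1$ on $\fs$, and form all $d$-fold Cartesian products. The result is a design, since summation over the $i$-th factor kills the $i$-th component. Part a) gives a \emph{rational design} of $55^d$ maps of the cube into itself. Part b) gives a \emph{disjoint design} of $J=13^d$ maps with disjoint images. Exactly $(J+1)/2$ of the latter preserve orientation.

\subsection{Correction of words}

A \emph{gate} is a map $g$ together with a rational box on which it is defined. We use two kinds. A \emph{simple gate} is a rational M\"obius map that changes at most one coordinate. A \emph{linear gate} is an element of $GL_d(\mathbb Q)$. A \emph{word} on a box is a sequence of gates such that each successive image of the box lies in the box of the next gate. A \emph{loop} is a word whose product is the identity.

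Suppose that every gate $g$ is assigned a vector field $e(g)$ on its box, called its \emph{error}. Define the error of a word by the rule
\[
e(g_2g_1)=e(g_1)+g_1^*e(g_2).
\]
This is the first order effect of replacing each $g$ by $g\circ(\id+e(g))$. Errors of the form $w-g^*w$ come from a change of coordinates and will be harmless.

\begin{Lem}\label{lem:simple}
Fix an index $i$, finitely many simple gates, and a cube $\Omega$ that contains their boxes and images. For each of these gates $g$ there is a word $\hat g$ in simple gates, with the same box and product, such that the following holds. For every assignment of errors from $\W$ there is a field $w\in\W$ on $\Omega$, parallel to $\p_i$, for which all the fields $e(\hat g)-w+g^*w$ have zero $i$-th component.

The field $w$ is a sum of $i$-th components of errors of certain gates, transformed by operators on $\fs$. These gates and operators do not depend on the assignment.
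\end{Lem}

\begin{proof}
Write $x=x_i$ and keep only the $i$-th components. They are $\fs$-valued functions of the other variables, depending linearly on the assignment. Let $\Lambda$ be the set of errors of loops on a box $I\times K$, where $I$ is the range of $x$.

\emph{The set $\Lambda$ is a module over the rational operators on $\fs$.} It is closed under addition. Let $E=\sum\gamma_j^*$ be as in Lemma~\ref{lem:design}a, and let $P_E=\prod\gamma_j^{-1}\gamma_j$. If we insert a loop $\ell$ into every pair, we get the error $Ee(\ell)+e(P_E)$. For $E=-1$ and $\ell=P_{-1}^2$ this equals $-e(P_{-1})$. Hence $-e(\ell)\in\Lambda$ for every loop $\ell$, and then $Ee(\ell)\in\Lambda$ for every $E$.

Conjugation by affine maps now shows that $\Lambda$ does not depend on $I$. So two words that agree on some interval have the same error modulo $\Lambda$.

\emph{Gates that act on $x$.} Let $K$ be the projection of $\Omega$, and compute modulo $\Lambda$. The operator $H_2^*$ multiplies $\p,x\p,x^2\p$ by $\frac12,1,2$. So after replacing $e(g)$ by $e(g)-w+g^*w$ with a suitable $w$, we may assume that $e(H_2)$ is a multiple of $x\p$. Since $H_a$ commutes with $H_2$, we get $e(H_a)=\sigma(a)x\p$. The relation $H_aT_c=T_{ac}H_a$ gives
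\begin{equation}\label{eq:HT}
H_a^*e(T_{ac})-e(T_c)=\sigma(a)\,c\,\p .
\end{equation}
Put $a=2$ and use $e(T_{2c})=(1+T_c^*)e(T_c)$. The coefficients of $x^2$ and $x$ show that $e(T_c)=\tau(c)\p$. The function $\tau$ is additive, so $\tau(c)=c\tau(1)$. Now \eqref{eq:HT} gives $\sigma=0$. Adding a multiple of $x\p$ to $w$, we make $\tau=0$. Thus all affine maps have zero error.

The relation $H_2^{-1}M_cH_2=M_c^2$ gives $H_2^*e(M_c)=(1+M_c^*)e(M_c)$. The coefficients of $1$ and $x$ show that $e(M_c)=\mu(c)x^2\p$. For small $a\ne0$, the map $M_cT_a$ equals $M_{c'}$ followed by an affine map, where $c'=c/(1-ac)$. So $\mu(c)(x+a)^2=\mu(c')x^2$, and $\mu=0$. Every M\"obius map of an interval is a composition of affine maps and a map $M_c$ of an interval containing $0$. Hence it has zero error.

\emph{Other gates.} Let $g$ act on another coordinate, and let $\gamma$ be an affine map of $x$. We know that $e(\gamma)$ is the error of a loop. Conjugating this loop by $g$, we get $g^*e(\gamma)\in\Lambda$ on the box of $g$. The relation $\gamma g=g\gamma$ then gives $(\gamma^*-1)e(g)\in\Lambda$. The maps $H_2$ and $T_1$ have no common invariant vector in $\fs$, so $e(g)\in\Lambda$.

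In both cases the corrected error of $g$ lies in $\Lambda$. We obtain $\hat g$ by putting before $g$ a loop with the opposite error.
\end{proof}

In the next lemma errors drift in time. Every gate has a positive integer duration. Words may also contain \emph{pauses}, that is, identity gates of any sufficiently large integer duration. Let $\mathcal Q\subset\W$ be the space of polynomial fields of degree at most $2$.

\begin{Lem}\label{lem:linear}
Suppose that simple gates and pauses have no errors. Suppose that a linear map $S$ applied at time $s$ has error $e_S(s)\in\mathcal Q$, polynomial in $s$ of degree at most $r$. Then every linear gate is the product of a word that has zero error for all such assignments. The sequence of gates in this word does not depend on the durations. Its total duration is at most a constant times the largest of the given durations and the minimal length of a pause.
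\end{Lem}

\begin{proof}
Let $\Lambda$ consist of the $\mathcal Q$-valued linear functions of the assignment which, on every cube, are errors of loops started at time $0$.

Let $\lambda\in\Lambda$. The same loop started at time $s$ has an error $\lambda(s)\in\mathcal Q$ of degree at most $r$ in $s$. Take a rational design $\gamma_0=\id,\dots,\gamma_{a-1}$. Split $\{0,\dots,a^{r+1}-1\}$ into classes $A_0,\dots,A_{a-1}$ according to the sum of the digits in base $a$, modulo $a$. These classes have equal power sums up to degree $r$ (Prouhet, see~\cite{Wr}). For each non-zero $s\in A_j$, run the loop at time $Ls$, conjugated by $\gamma_j$. Here $L$ is large, and the gaps are filled with pauses. The total error is exactly $-\lambda(0)$.

Thus $-\lambda$ can be produced arbitrarily late. The same holds for $\lambda=\sum_{j\ne0}\gamma_j^*(-\lambda)$, and hence for any integer combination of rational M\"obius pull-backs of $\lambda$. In particular, $\Lambda$ is a group.

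It is a vector space over $\mathbb Q$. Indeed, let $E_i$ be a sum of pull-backs in the coordinate $x_i$ that acts on $\fs$ as $1/q$. Then $\prod_i(1-qE_i)=0$ on $\W$, and this expresses $1/q$ as an integer combination of pull-backs. The space $\Lambda$ is also invariant under rational affine maps: conjugate a loop by a linear gate, and subtract the same word with the loop replaced by a pause.

Homotheties now show that $\Lambda$ contains the homogeneous parts of its elements. If a constant field lies in $\Lambda$, then $\phi\p_1\in\Lambda$ for each of its coefficients $\phi$. Lemma~\ref{lem:design}a gives $\phi x_1\p_1\in\Lambda$, and linear maps give $\phi x_i\p_j\in\Lambda$ for all $i,j$.

Let $\gamma$ be a rational homothety or translation. Then $\gamma'=S\gamma S^{-1}$ is of the same kind, so it has no error. Compare the loops $S^{-1}\gamma'^{-1}S\gamma$ and $S^{-1}S$, padded so that their linear gates occur at the same times. If $S$ occurs at time $s_0$ and $e=e_S(s_0)$, we get $(\gamma^*-1)e\in\Lambda$. A homothety shows that the constant and quadratic parts of $e$ lie in $\Lambda$. Translations show that the columns of its linear part do. Hence $e\in\Lambda$.

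The required word applies $S$ at time $s_0$, and then a loop with error $-(S^{-1})^*e$. The durations affect only the lengths of the pauses, and they do so linearly.
\end{proof}

\section{The automaton}\label{sec:aut}

The lemmas above require a gate to have essentially the same error each time it is used. But a map that runs a long program has to remember its place in it, and different places may be perturbed differently. In this section we remove this difficulty.

\subsection{Instructions}\label{ss:instr}

Our automaton has real registers $u_1,\dots,u_d$, at most $n$ working states $q=1,2,\dots$, an entry state $2N$ and an exit state $-2N$. It has access to a \emph{table} $\beta\colon[n]^k\to[n]$. The \emph{digit} $[u_i]$ is the integer nearest to $u_i$. It is used only when $|u_i-[u_i]|\le\frac14$.

A step applies $\rho$, then applies the instruction of the current state $q$, and then passes to a new state determined by $q$ and $[u_3]$. We require that $q$ be determined by the new state and $[u_3]$. In all our runs $|u|\le N-1$ and $|u_1|,|u_2|\le\frac14$. The instructions are the following maps and their inverses.

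\begin{itemize}
\item[(I1)] A translation of one register by at most $N$, its multiplication by a number in $[1,2]$, a linear shear with coefficient at most $1$, or a half-turn of two registers. No instruction involves both $u_1$ and $u_2$.
\item[(I2)] The map $M_1$ applied to a register with $|u_i|\le\frac14$.
\item[(I3)] Adding to a register an arbitrary integer function, bounded by $N$, of the digits of at most three other registers.
\item[(I4)] Adding to a fixed register the value of $\beta$ at the digits of $k$ other fixed registers.
\end{itemize}
Instructions (I3) and (I4) do not involve $u_1,u_2,u_d$.

An idle step cancels $\rho$. So we may ignore $\rho$, or combine it with a half-turn to reflect any register. Scaling a register by a fixed power of $n$ takes $O(\log n)$ states. To branch on a digit we copy it to $u_3$. The reverse operation merges states that are distinguished by a digit. In this way one register can count $n$ repetitions of a routine. Every routine can be run backwards, which serves to erase scratch digits~\cite{Be}.

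Represent a configuration $(q,u)$ by the point $u+qe_1\in\R^d$. Then a step is the restriction of $F_0\circ\rho$, for a diffeomorphism $F_0$ defined as follows. Let $\chi$ be a bump function equal to $1$ on $[-\frac13,\frac13]$ and supported in $(-\frac12,\frac12)$. Extend functions of digits to smooth functions by means of the translates of $\chi$. Instructions (I1)--(I3) are time-one maps of evident fields $X_q$; for (I2) take $\chi(u_i)u_i^2\p_i$. The map $F_0$ is the composition of the following maps:

1) the time-one map of $\sum\chi(u_1-q)X_q$, over the instructions that do not involve $u_1$;

2) the commutator $\Gamma^{-1}\mathsf B^{-1}\Gamma\mathsf B$, which performs (I4);

3) the shears $u_2\mapsto u_2+[u_1]$ and $u_1\mapsto u_1-[u_2]$, which move the state to $u_2$;

4) the time-one map of $\sum\chi(u_2-q)X_q$, over the remaining instructions;

5) a shear that adds the new state to $u_1$, and a shear that subtracts the old state from $u_2$.

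In 2), the map $\Gamma$ adds $\sum\pm\chi(u_1-q)\,u_d$ to the target register of (I4), the sum being taken over the states with this instruction or its inverse. The map $\mathsf B$ is the shear
\begin{equation}\label{eq:B}
u_d\mapsto u_d+\sum_{j\in[n]^k}\beta(j)\prod_\nu\chi(u_\nu-j_\nu),
\end{equation}
where $\nu$ runs over the $k$ registers of (I4). We multiply the generating fields of all these maps, except $\mathsf B$, by a fixed function of $u/N$ that equals $1$ for $|u|\le3N$ and $0$ for $|u|\ge4N$. Then $F_0$ is supported in $\{|u|\le5N\}$.

\subsection{Running a program}\label{ss:run}

Put $k'=3k-3$. A \emph{symbol} is a gate together with a \emph{move} in $\mathbb Z^{k'}$. A \emph{program} is a sequence of symbols from an alphabet of fixed size, together with an initial \emph{address}. Each move is added to the address. All the addresses must be distinct and lie in $[1,N/2]^{k'}$.

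We also require the program to be \emph{readable}. This means that two functions of the address can be computed by (I3) and (I4), with numbers of instructions and scratch registers that depend on $k$ only. These functions are the current symbol (``halt'' at the last address) and the preceding symbol (``start'' at the first address).

Besides $u_1,u_2,u_3,u_d$ and the scratch registers, we use two blocks $Y,Y'$ of $2k'$ registers each, a label register, an output register, and two banks of $b$ registers. This determines $d$. In the \emph{normal position} the registers hold
\[
u=\eta\xi+\eta^{1/2}t .
\]
Here the \emph{data} $\xi$ lies in a fixed cube of $\R^d$, and $t$ is an integer vector of \emph{counters} placed in $Y$. Note that all $d$ registers carry data. Between two symbols the counters are the address, placed in the first half of $Y$. We use four routines.

\medskip\emph{M\"obius maps.} Consider a register that holds no counter. Up to affine maps, we have to apply $M_1$ to its data, on an interval containing $0$. Instruction (I2) acts on the data as $M_\eta$. We repeat it $1/\eta=n^b$ times, using $b$ nested counts in a bank that does not contain this register.

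\medskip\emph{Queries.} Let $\phi(t)$ be one of the two functions above, or the indicator of vanishing of a counter. A query puts the value $\phi(t)$ into the state and leaves the registers unchanged. It makes many calls to one subroutine, the \emph{reading}. The reading multiplies $Y$ and $Y'$ by $\eta^{-1/2}$, so that the counters become digits. It adds $\phi(t)$ to the output register, exchanges the digits of $Y$ and $Y'$, and scales the two blocks back. Thus the counters are in $Y$ before the odd calls and in $Y'$ before the even ones.

Each place of call has its own integer label $\ell$. The caller multiplies the label register by $\eta^{-1/2}$ and adds $\ell$ to it. The calling states are merged, and the register is multiplied by $\eta^{3/2}$. After the reading these operations are undone. After the first call the output digit is moved to the state. After the later calls it is known, and is subtracted.

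Between the calls we apply M\"obius maps to the data. Take a rational design on the data cube, and write it as $A\times A'$, where $A$ acts on $Y$ and $A'$ acts on the other registers. Before an odd call we may change the factor in $A'$, and before an even call the factor in $A$. Follow an Euler circuit of the complete bipartite directed graph on $A\sqcup A'$ whose last edge leads from $\id\in A'$ to $\id\in A$. Then the data takes each value $\gamma(\xi)$ of the design at exactly one odd and one even call, and returns to $\xi$.

We run this circuit three times. We choose the labels so that the three labels of each edge sum to zero, for each value of $\phi$. The very first label is common to all values of $\phi$, and otherwise the labels are distinct.

A query run backwards erases the value $\phi(t)$ from the state.

\medskip\emph{Transfer.} To move the address to the second half of $Y$, treat its entries one by one. Subtract $1$ from the entry and add $1$ to its partner, until a query says that the entry is zero. At the head of this cycle the states are merged by the backward query that asks whether the partner is zero. The transfer back is similar.

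\medskip\emph{The main cycle.} Query the current symbol, apply its gate to the data, add its move to the address, and erase the symbol by the backward query of the preceding symbol. A linear gate is applied as a product of scalings and of shears that involve $u_d$. An operation that involves the first half of $Y$ is enclosed between two transfers.

In the entry state $u=\xi/100$, with $\xi\in Z$. The automaton scales the registers down to $\eta\xi$, keeping the ratios of their scales bounded. It sets the first address and joins the main cycle at the erasing of ``start''. On reading ``halt'' it removes the address, scales back in the same way, and exits.

\medskip
This automaton has $O(\log n)$ states. Its sequence of states does not depend on the data.

\subsection{The errors of the symbols}

Suppose that every step is preceded by $\id+v$, where $\|v\|_{C^r}\le N\delta$ in the coordinates $u$. The \emph{frame} $\varphi(\xi)$ of a step is the unperturbed position before this step, as a function of the data at the beginning of the symbol. Below we assign to each step a \emph{center} $z$. The \emph{error of the step} is the pull-back by $\varphi$ of the Taylor polynomial of $v$ at $z$ of degree $r-1$. The error of a symbol is the sum of the errors of its steps.

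Call a field \emph{moderate} if each of its $C^j$ norms is $O(n^C\delta/\eta)$.

\begin{Prop}\label{prop:symbol}
The error of a symbol $\sigma$ at the address $t$ equals $e_\sigma(t)+O(n^C\eta\delta)$ in $C^r$. Here $e_\sigma$ is a polynomial in $t/N$ of degree at most $r$, with coefficients $O(n^{C'}\delta)$. For a simple gate, each coefficient is the sum of a field from $\fh$ and a moderate field from $\W$. For a linear gate, it is the sum of a field from $\mathcal Q$ and a moderate field.

The $C^r$ norms of the pulled back Taylor remainders sum to $O(n^C\eta\delta)$.
\end{Prop}

\begin{proof}
Consider a simple gate. Outside the readings a frame has the form
\[
\varphi(\xi)=z+\eta^{1/2}\tilde t+\big(s_1\gamma_1(\xi_1),\dots,s_d\gamma_d(\xi_d)\big).
\]
Here $\tilde t$ are the current counters, and the $\gamma_i$ belong to a fixed compact family of M\"obius maps. The center $z$ holds the state, the digits and the label. The objects $z,s_i,\gamma_i$ depend on the counters only through the answers to the queries. There are $O(N/\eta)$ steps with all $s_i$ of order $\eta$. In the remaining $O(N\log n)$ steps, the scale of the label register lies between $\eta^2$ and $\eta^{1/2}$, and the other scales are of order $\eta$.

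The $i$-th component of the error of a step is a sum of terms
\[
O(N\delta)\,(\eta^{1/2}\tilde t)^{\omega}\,\frac{\prod_j(s_j\gamma_j)^{a_j}}{s_i\gamma_i'},
\]
with multi-indices $\omega$ and $a$. The terms with $a_i\ge3$ are $O(N\delta s_i^2)$, and their total is $O(n^C\eta\delta)$. The other terms lie in $\W$. For $a=0$ they lie in $\fh$. For $a\ne0$ they are $O(N\delta\max_j|s_j/s_i|)$, and their total is moderate. All the terms are polynomials in $\tilde t/N$ of degree less than $r$. Summation over a transfer raises the degree in $t/N$ by at most one.

Now take one step of a reading, and consider it in all the calls of one query that have a given parity. The frames are
\[
z+\ell\eta^{3/2}e_{\rm label}+\operatorname{diag}(s_i)\,\gamma(\xi),\qquad \eta^2\le|s_i|\le\eta^{1/2}.
\]
Here $z$ may depend on the counters in any way, but it does not depend on $\ell$ or on the element $\gamma$ of the design. Expand as above. The terms with $a_i\ge3$, and those of degree at least $2$ in $\ell$, are $O(N\delta\eta)$. What remains has the form $\gamma^*(v'+\ell v'')$, where $v',v''\in\W$ are the same in all these calls. The terms with $v'$ cancel because $\gamma$ runs over a design. The terms with $v''$ cancel by the choice of the labels. So all the readings together contribute $O(n^C\eta\delta)$.

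For a linear gate some of these fields are further pulled back by fixed linear maps, which send $\fh$ into $\mathcal Q$.

Finally, $\varphi-z$ and its derivatives are $O(N\eta^{1/2})=O(\eta^{2/5})$. So one pulled back remainder is $O(N\delta\,\eta^{2r/5}\eta^{-2})=O(N\delta\eta^2)$, and there are $O(N/\eta)$ of them.
\end{proof}

\subsection{Macros}

Write addresses as $t=(p,t')$, where $p\in\mathbb Z$. Let a fixed finite set of gates be given. We call them \emph{letters}.

\begin{Prop}\label{prop:macro}
There is a fixed integer $h$ and, for each letter $\lambda$ and each integer vector $\Delta=O(n)$, a word of $O(\log n)$ symbols with product $\lambda$, called a macro, with the following properties.

a) Exactly $h$ symbols of the macro, the last one included, change $t'$ by $\Delta$ and decrease $p$. The other symbols preserve $t'$, increase $p$, and do not depend on $\Delta$. During the macro $p$ varies by $O(\log n)$ and returns to its initial value. The number of distinct symbols is bounded.

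b) If a program consists of macros with boundedly many values of $\Delta$, then there are fields $w(t)\in\W$ such that the error of a macro leading from $t$ to $t^+$ is
\[
w(t)-\lambda^*w(t^+)+O(n^C\eta^{1/3}\delta)\quad\text{in }C^r.
\]
Each $C^j$ norm of $w(t)$ is $O(n^{C'}\delta)$.
\end{Prop}

\begin{proof}
Put $h=55^{d(r+1)}$, and regard $p/h$ as time. Ordinary symbols have the move $(h,0)$.

\emph{Simple gates.} Suppose that the $i$-th components of their errors have degree at most $j$ in $t$. Apply Lemma~\ref{lem:simple} to each coefficient of degree $j$. This gives words $\hat g$ and a polynomial $w(t)$. A shift of $t$ does not change the terms of top degree. So the $i$-th component of
\[
e(\hat g)(t)-w(t)+g^*w(t^+)
\]
has degree less than $j$, and the degrees of the other components do not grow. Regard the words $\hat g$ as new gates with these corrected errors, and repeat. After $d(r+1)$ rounds no polynomial part is left. The finite sets of gates are chosen backwards, starting from those needed below.

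All these words are fixed, so the remainder is still $O(n^C\eta\delta)$. From now on $w(t)$ is the sum of the fields from all the rounds, and all errors are corrected by it. The operations used preserve $\fh$ and preserve moderate fields. So each coefficient of $w$ is the sum of a field from $\fh$ and a moderate one.

\emph{Identity symbols with other moves.} The corrected error of such a symbol $\ell$ is a $\W$-valued polynomial in $t$, up to the remainder. Replace $\ell$ by $\prod\gamma^{-1}\ell\gamma$. Here $\gamma$ runs over a rational design, the identity comes last, and the maps $\gamma^{\pm1}$ are made of the corrected simple gates. This lowers the degree. After $r+1$ repetitions we get a word without polynomial error, which contains $\ell$ exactly $h$ times and ends with it. The moves $(a,0)$, $a\ge1$, give pauses of every sufficiently large integer duration.

\emph{Linear gates.} Conjugate a linear gate by the homothety $\xi\mapsto\e\xi$, where $\e$ is a power of two comparable to $\eta^{2/3}$. This takes $O(\log n)$ corrected simple gates. A moderate field becomes a field from $\mathcal Q$ plus $O(\e^2n^C\delta/\eta)$. The remainders become $O(n^C\eta\delta/\e)$. Both bounds are $O(n^C\eta^{1/3}\delta)$. Lemma~\ref{lem:linear} now removes the polynomial part, using boundedly many gates and pauses.

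The macro consists of the corrected word for $\lambda$, followed by the corrected identity symbol with the move $(-L_\lambda,\Delta)$. Here $L_\lambda$ is the total duration of all the other symbols of the macro.
\end{proof}

\section{Construction of the center of the ball}\label{sec:center}

We use two standard facts. First, let finitely many disjoint closed balls in a connected open set of $\R^d$ be embedded in this set, with disjoint images and preserving orientation. Then these embeddings extend to a diffeomorphism that is isotopic to the identity with compact support in the set~\cite{Pa}. Second, the group of diffeomorphisms of $\R^d$ isotopic to the identity with compact support is simple~\cite{Th,Ba}. Hence each of its elements is a finite product of time-one maps of compactly supported fields. All the fixed diffeomorphisms below belong to this group, up to a factor $\rho$.

\subsection{The map $F$}

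Place the automaton in $\Pi_-$ by the coordinates $u=N(x-(-20,0))$. Let $R_1,R_2$ be diffeomorphisms that are the identity on the \emph{working cube} $\{|u|\le N\}$ and satisfy the following conditions.

The map $R_1$ is supported in $\{|x|<32\}$. It sends $x\in Z$ to the point $u=2Ne_1+x/100$.

The map $R_2$ is supported in $\{|x|<40\}$. It sends the point $u=-2Ne_1+x/100$ to $x$, for $x\in Z'$. It sends $\{|x|\le32\}$ into a fixed compact subset of $\Int\Pi$. It sends a fixed closed ball $V_0\subset\{33<|x|<39\}$ onto a fixed subset of $\Int V$.

Each $R_i$ is a composition of a fixed diffeomorphism and the flow, for time $O(\log n)$, of a radial field supported near the point $u=\pm2Ne_1$. Put
\[
F'=R_2F_0R_1,\qquad F=F'\circ\rho .
\]
Thus $F$ feeds a point of $Z$ to the automaton as data, runs the program, and displays the result in $Z'$.

\subsection{The map to be programmed}

The errors made near the display are not covered by Proposition~\ref{prop:macro}. To cancel them, we simulate one step of $F$ by $J$ runs of the program, displayed in the frames of a disjoint design. Recall that $J$ is odd. Put
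\[
c_j^\pm(x)=\rho^jx\pm100je_1\quad(0\le j<J),\qquad c_J^\pm=\rho,\qquad \cC_0=\{|x|\le100J+1\}.
\]
Order a disjoint design $\gamma_0,\dots,\gamma_{J-1}$ on $[-30,30]^d$ so that $\gamma_j$ has orientation $(-1)^j$. Choose a fixed diffeomorphism $K$ with the following properties.
\begin{itemize}
\item[(K1)] $Kc_j^\pm=A_\pm\gamma_j$ near $\Pi_\pm$ for $j<J$, where $A_\pm$ are homotheties that send all the images into $\Int B_\pm$.
\item[(K2)] $K(\cC_0)\subset\Int Z'$, the set $\cC=K^{-1}(Z)$ is a box, and $\theta>100J+1$ on $K^{-1}(V)$.
\item[(K3)] For $x\in\cC$, we have $|\theta(Kx)|\le2$ if and only if $|\theta(x)|\le\frac12$. In this case $\theta(Kx)=4\theta(x)$.
\end{itemize}
To get $K$, start with a coordinatewise map that satisfies (K2) and (K3). Then move the $2J$ boxes inside $\Int Z'\cap\{|\theta|>2\}$.

Let $\Psi$ be the time $\log n$ map of a fixed field that equals $p_\pm-x$ on $B_\pm$, is radial around $p_\pm$, and is supported in the concentric balls of radius $\frac32$. On $B_\pm$ it is a homothety with ratio $1/n$.

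Consider the slabs
\[
P_j^\pm=\cC\cap\{100j+\tfrac14\le\pm\theta\le100(j+1)-\tfrac14\},\qquad 0\le j\le J,
\]
with the lower bound replaced by $\frac18$ for $j=0$ and the upper bound dropped for $j=J$. Let $\pi_\pm$ be a coordinatewise increasing embedding of $\R^d$ in the $0.2$-neighborhood of $\Pi_\pm$, equal to the identity on the $0.1$-neighborhood. Choose a fixed orientation reversing diffeomorphism $g_1$ such that
\[
g_1(\cC)\subset\Int\cC_0,\qquad g_1=c^\pm_{j+1}\pi_\pm(c_j^\pm)^{-1}\ \text{ on }P_j^\pm\ (j<J),\qquad g_1(P_J^\pm)\subset V_0 .
\]
Let $g_0$ change only $\theta$, and only within distance $\frac12$ of the values $\pm100j$, $1\le j\le J$. Let it stretch the $\e$-neighborhoods of these values affinely onto their $\frac14$-neighborhoods. Denote by $E$ the part of $\cC_0$ where $\theta$ lies in these $\e$-neighborhoods. Put $g=g_1g_0$, and fix $\e$ so small that
\begin{equation}\label{eq:vol}
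|\det Dg|\ge2\quad\text{on }E .
\end{equation}
Let $G=F'g$. It sends $\cC$ into a fixed compact subset of $\Int\cC_0$. Near $\Pi_\pm$ we have
\begin{equation}\label{eq:GJ}
G^j=c_j^\pm\quad(j<J),\qquad G^J=F .
\end{equation}
Our program will approximate the map
\[
\Phi=\Psi K\circ G\circ K^{-1}\Psi^{-1}\colon Z\to\Int Z' .
\]

\subsection{Programming diffeomorphisms}

\begin{Def}
A diffeomorphism depending on $n$ is \emph{programmable with exponent $C$} if the following holds for every $a$ and every cube. There is a word on this cube in a fixed finite set of gates, of length $O(n^C)$, whose product is $O(n^{-a})$-close to the diffeomorphism in $C^a$. The initial segments $\psi$ of this word satisfy
\begin{equation}\label{eq:tame}
|D^j\psi|=O(n^{Cj})\quad(j\le a),\qquad |(D\psi)^{-1}|=O(n^C).
\end{equation}
\end{Def}

\begin{Lem}\label{lem:prog}
Let $X$ be a sum of $O(n^c)$ fields $\zeta Y$, where $\zeta$ belongs to a fixed finite set of smooth functions and $Y$ depends on at most five coordinates. Suppose that on bounded sets $|D^jY|=O(n^{c(j+1)})$ and $|D^j\exp(sX)|=O(n^{cj})$, for all $j\ge0$ and $|s|\le1$. Then $\exp X$ is programmable with an exponent that depends on $c$ only. The set of gates may be taken the same for all fields with the same bounds.
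\end{Lem}

\begin{proof}
Call a field $U$ \emph{available} if $|D^jU|=O(n^{C(j+1)})$ and $\exp(sU)$ is programmable, uniformly for $|s|\le n^{-C}$. Below, the exponents change an absolute number of times, by rules that do not involve $a$ or $d$.

\emph{Product formulas.} The bracket of two available fields is available. So is a linear combination of $O(n^C)$ of them with coefficients $O(n^C)$. To see this, let $U$ be the new field. A product of the given flows has a formal expansion
\[
A(s)=\exp\big(s^qU+s^jU'+O(s^{j+1})\big),\qquad q\in\{1,2\},\quad j>q .
\]
Choose $\mu,\nu>0$ with $2\mu^j=\nu^j$ and $2\mu^q-\nu^q=1$. Then $A(\mu s)^2A(\nu s)^{-1}$ has the same form with $j+1$ in place of $j$, compare~\cite{Su}. So any order $j$ costs only a constant factor in length. By Taylor's formula the $C^a$ error is $O(n^{C_1a}(n^{C_1}s)^j)$ for some exponent $C_1$. Take $s\le n^{-C_1-1}$ and $j$ large.

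\emph{Quadratic fields.} The linear shear with coefficient $1/n$ is conjugate to the unit shear by $\log_2n$ scalings. Its commutator with a translation by $s$ is a translation by $s/n$. This gives the translations by $n^{-j}$, and then all translations, by expansion in base $n$. So constant fields are available. Conjugation by $M_c$, for fixed small rational $c$, gives $(1-cx_1)^2\p_1$, and hence $x_1\p_1$ and $x_1^2\p_1$. Conjugation by finitely many linear gates then gives all of $\mathcal Q$.

\emph{Harmonics.} Repetition of short flows shows that rotations are programmable. So is the flow of $x_1(x_2\p_3-x_3\p_2)$ for time $\pm\omega$, where $\omega=O(n^C)$. It transforms $\p_2$ into $\cos(\omega x_1)\p_2\pm\sin(\omega x_1)\p_3$. Hence $\phi(x_1)\p_2$ is available for every sinusoid $\phi$ of frequency $\omega$. So is
\[
\phi\,\p_1=[\phi\,\p_2,\,x_2\p_1]+\tfrac12[\phi'\p_2,\,x_2^2\p_2].
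\]
Rotations now give all Fourier modes of frequency $O(n^C)$.

\emph{The field $X$.} Cut off each factor outside a large cube in its own variables, and expand it in a Fourier series. Keep the frequencies up to $n^{1/d}$ for $\zeta$, and up to $n^{c+1}$ for $Y$. We get an available field with $O(n^{6c+6})$ modes. It differs from $X$ by less than any power of $n$ in every $C^j$. Repeat its short-time word $O(n^C)$ times. By the bounds on $\exp(sX)$, approximation errors grow only polynomially. So the partial products stay close to $\exp(sX)$, and \eqref{eq:tame} follows.
\end{proof}

Lemma~\ref{lem:prog} applies, with an absolute constant $c$, to the flows that make up $K,g,\Psi,R_1,R_2$ and $F_0$. For $F_0$, note that the coordinates read as a state or as digits are constant along each flow. In the moving coordinates the Lipschitz constant is $O(1)$. Fixed diffeomorphisms affect only the constants, and the number of the other factors is absolute. Also, $\mathsf B^{-1}=\rho\mathsf B\rho$.

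We conclude that $\Phi$ is programmable with an absolute exponent, if $\mathsf B$ is admitted as an additional gate. The word does not depend on the table. The set of gates depends neither on the table nor on the automaton.

The shears $u_d\mapsto u_d+a\prod_\nu\chi(u_\nu)$, $a\in[n]$, are programmable with an absolute exponent too. Indeed, take two other registers $u',u''$. The commutator of the shears that add $\chi(u_\nu)u'$ to $u''$ and a function $\phi$ to $u'$ adds $\chi(u_\nu)\phi$ to $u''$. So $O(2^k)$ shears from Lemma~\ref{lem:prog} suffice. Their partial products are affine in $(u',u'')$, with coefficients polynomial in the $\chi(u_\nu)$. Hence $k$ affects only the constants.

\emph{We choose $k$ so that $k-2$ exceeds these absolute exponents.}

\subsection{The table}

It remains to make the program describe itself. Order $[n]^k$ lexicographically, and let $j^+$ be the cyclic successor of $j$. The vector $j^+-j$ takes $k+1$ values, which we number by $i(j)\in\{1,\dots,k+1\}$. Let $S_{a,i}$ be a word for the shear with amplitude $a$ above, followed by the translation of the $k$ registers by minus the $i$-th of these vectors. Then
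\begin{equation}\label{eq:Bword}
\text{the words }S_{\beta(j),i(j)},\ j\in[n]^k,\text{ applied in order, approximate }\mathsf B .
\end{equation}
The partial products are close to compositions of a translation and a partial sum in~\eqref{eq:B}, so they satisfy~\eqref{eq:tame}.

Take all the accuracies so high that, after the substitution~\eqref{eq:Bword}, every factor of $\Phi$ is approximated to within $O(\delta^3)$ in $C^{r+2}$. Let the letters be the gates used, together with the identity. They do not depend on the automaton. Encode the letters and $\mathsf B$ by elements of $[n]$.

Define a sequence of letters, indexed lexicographically by
\[
z=(l,j,l')\in[n]^{k-2}\times[n]^k\times[n]^{k-2}.
\]
If $\beta(0,0,l)$ is the code of $\mathsf B$, take the letter with the code $\beta(\beta(j),i(j),l')$. Otherwise take the letter with the code $\beta(0,0,l)$ for $(j,l')=0$, and the identity for $(j,l')\ne0$. Replace the letter number $z$ by its macro with $\Delta=z^+-z$, and halt at the last $z$. This is our program. Its addresses are
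\[
\big(p,\ hz+a(z^+-z)\big)+(n,\dots,n),\qquad 0\le a<h,\quad p=O(\log n).
\]
After removing the shift, the most significant entry of $t'$ that is not divisible by $h$, if any, determines $a$ and the place of the carry. This determines $z$. For given $z$ and $a$, the entry $p$ increases. So the addresses are distinct. The same decoding and three uses of the table give the current symbol, and likewise the preceding one. So the program is readable, by routines that do not depend on $\beta$.

The automaton is now defined. Hence so is the word for $\Phi$ in the letters and $\mathsf B$. Pad this word and the words $S_{a,i}$ by identities to length $n^{k-2}$. Let $\beta(0,0,\cdot)$ be the code of the word for $\Phi$. Let $\beta(a,i,\cdot)$ be the code of $S_{a,i}$ for $1\le i\le k+1$, and put $\beta=0$ elsewhere.

With this table, the program is the word for $\Phi$ with~\eqref{eq:Bword} substituted for $\mathsf B$. This completes the construction of $F$.

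\section{Renormalization of the perturbed map}\label{sec:ren}

Let $f\in\mathcal B=\mathcal B(F,\delta)$. Let $t_*$ be the address at which the word for $G$ ends and the word for $K$ begins. Denote by $\Sigma(\xi)$ the normal position at this address with data $\xi\in\cC_0$. Let $L$ be the number of steps in a run of the program.

The number $L$, the frames and their inverses are bounded by $n^{C'}$. So for large $m$ the $f$-orbit of $\Sigma(\xi)$ follows the program, and is displayed at the point $\Psi K(\xi)+O(n^{C'}\delta)$. If this point lies in $\Pi_\pm$, the orbit goes on to follow the next run. If it lies in $\Pi_0$, the orbit either terminates or enters the automaton with data from $Q$. This defines a partial map $\tilde G\colon\cC_0\to\cC_0$ by
\[
f^L\circ\Sigma=\Sigma\circ\tilde G .
\]
Of these $L$ points, all but the displayed one lie in the working cube. Property (K3) gives the following two statements.
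\begin{itemize}
\item[(G1)] On $\{|\theta|\ge0.9\}$, the map $\tilde G$ is $O(n^{C'}\delta)$-close to $G$ in $C^1$.
\item[(G2)] On $\{|\theta|\le1.1\}$, the point $\tilde G(\xi)$ is either undefined or $O(n^{C'}\delta)$-close to $G(\xi')$, for some $\xi'\in\cC$ with $\frac18\le|\theta(\xi')|\le1.1$.
\end{itemize}
Let $w$ be given by Proposition~\ref{prop:macro}. Put $w_*=w(t_*)$, $\kappa=\id-w_*$, and
\[
\mathcal Rf=\kappa^{-1}\tilde G^J\kappa\,|_\Pi .
\]

\begin{Prop}\label{prop:ren}
For a suitable choice of $b$, $m$ and $n$, we have $\mathcal R(\mathcal B)\subset\mathcal B$.
\end{Prop}

\begin{proof}
We check the three conditions of Definition~\ref{def:ball}. Condition 3) is inherited from $f$.

Let $x\in\Pi_0$. By (G2) and (G1), the point $\mathcal Rf(x)$, if defined, is $O(n^{C'}\delta)$-close to $G^J(\xi')=F(\pi_\pm^J\xi')$. The point $\pi_\pm^J\xi'$ has $0.8\le|\theta|\le1.1$ and $|y|\le9.2$. So it lies at a fixed distance from the boundary of $Q$. The Lipschitz constant of $F^{-1}$ is $O(n^C)$, and 2) follows for large $m$.

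To prove 1), follow a point of $\Pi_\pm$ through the $J$ runs. By~\eqref{eq:GJ} and (K1), the $j$-th display is, up to the accuracy of the program,
\[
\iota_j=\Psi A_\pm\gamma_j .
\]
Since $\Psi A_\pm$ is a homothety, $\sum_j\iota_j^*=0$ on $\W$. We add up the errors of all the steps, pulled back to $\Pi_\pm$.

\emph{Macros.} There are $O(n^{3k})$ of them. By~\eqref{eq:tame}, their remainders sum to $O(n^C\eta^{1/3}\delta)$. The terms with $w$ telescope. What is left is $w_*-F^*w_*$ and the sum
\[
\sum_j\iota_j^*\big(w(t_{\rm first})-w(t_{\rm last})\big)=0 .
\]

\emph{Steps between the last and the first address.} By the proof of Proposition~\ref{prop:symbol}, the two queries contribute $\iota_j^*$ of one and the same field from $\W$, up to $O(n^C\eta\delta)$. There are $O(\log n)$ other steps, including the display. In the coordinates $x$ their frames are diagonal affine maps of the data, with comparable coefficients of modulus at most $1$. Take the image of $p_\pm$ as the center. After composition with $\iota_j$ the scales are $O(1/n)$. So the terms with $a_i\ge3$ and the Taylor remainder are $O(\delta/n^2)$. The other terms are again $\iota_j^*$ of a field from $\W$ that does not depend on $j$. All these fields from $\W$ cancel in the sum over $j$.

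\emph{Higher order terms.} Let $\varphi_0,\varphi_1,\dots$ be the frames of all the steps, as functions of a point near $\Pi_\pm$. The map $\tilde G^J$ is the unperturbed map, preceded by the composition of the maps $\varphi_i^{-1}(\id+v)\varphi_i$. Each of them equals $\id+e_i+e_i'$. Here $e_i$ is the error of the step, which is $O(n^{C'}\delta)$ in $C^{r+1}$. The field $e_i'$ is the pulled back Taylor remainder plus $O(n^{C'}\delta^2)$ in $C^r$. So the composition equals
\[
\id+\sum e_i+O\Big(\sum\|e_i'\|_{C^r}\Big)+O(n^{C'}\delta^2)\quad\text{in }C^r .
\]
The inaccuracy of the program is absorbed in the last term.

Conjugation by $\kappa$ removes $w_*-F^*w_*$, up to another $O(n^{C'}\delta^2)$. Thus $\mathcal Rf=F\circ(\id+v_1)$ on $\Pi_\pm$, where
\[
\|v_1\|_{C^r}=O\big(n^C\eta^{1/3}+n^{-2}\log n+n^{C'}\delta\big)\,\delta ,
\]
uniformly in $f$. The exponent $C$ does not depend on $b,d,m$, so we can choose $b>3C$. This determines $d$ and $C'$. Then choose $m$ larger than all the exponents $C'$ above. For large $n$ we get $\|v_1\|_{C^r}\le\delta$.
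\end{proof}

\section{The invisibility of the set $\Pi_+$}\label{sec:invis}

Here we prove part A of Theorem~\ref{thm:map}.

\begin{Lem}\label{lem:enter}
Almost every infinite orbit of $f\in\mathcal B$ that meets $\Pi\setminus\Pi_-$ also meets $\Sigma\kappa(\Pi)$.
\end{Lem}

\begin{proof}
The image of a point of $\Pi\setminus\Pi_-$ lies in $F(Z)$. So the orbit enters the automaton and reaches $\Sigma(\cC_0)$. From then on it is described by $\tilde G$.

Suppose that the $\tilde G$-orbit has a point outside $E$. By (G1) and (G2), its next point is close to a set $F'g_1(P_j^\pm)$. It then passes through the following slabs. After at most $J$ steps it is close to $F'(V_0)$ or to the $F$-image of the $0.2$-neighborhood of $\Pi_\pm$. These sets lie in a fixed compact part of $\Int\Pi$, so the orbit is in $\kappa(\Pi)$.

Let $E_\infty$ be the set of points whose $\tilde G$-orbits stay in $E$ forever. Their images lie outside the support of $F'$. By (G1), $\tilde G$ is $C^1$-close to the fixed diffeomorphism $g$ in a neighborhood of $E_\infty$ of fixed size. So it is injective on $E_\infty$, with Jacobian at least $\frac32$ in modulus by~\eqref{eq:vol}. Since $\tilde G(E_\infty)\subset E_\infty$, this set is null. The orbits that hit $\Sigma(E_\infty)$ form a null set as well.
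\end{proof}

Let $\nu(f)$ be the essential supremum of the upper frequency of visits to $\Pi\setminus\Pi_-$. For finite orbits we set this frequency to zero. Let $\nu^*$ be the supremum of $\nu(f)$ over $\mathcal B$.

Consider an orbit that starts at $\Sigma\kappa(x)$. One step of $\mathcal Rf$ takes $JL$ steps of $f$. Only the $J$ displayed points can lie outside $\Pi_-$. If the step of $\mathcal Rf$ starts in $\Pi_-$, these points lie in $B_-\subset\Pi_-$ too. Hence the upper frequency for this orbit is at most $1/L$ times that for the $\mathcal Rf$-orbit of $x$. By Lemma~\ref{lem:enter} and Proposition~\ref{prop:ren},
\[
\nu(f)\le\nu(\mathcal Rf)/L\le\nu^*/L .
\]
As $L\ge2$, we get $\nu^*=0$. Part A is proved.

\section{Returns to the invisible set}\label{sec:return}

Here we prove part B. Let $\tau(f)\le\infty$ be the smallest number of visits to $B_+$ made by an orbit that starts in $V$. Let $\tau_*$ be the infimum of $\tau(f)$ over $\mathcal B$.

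A point $x\in V$ enters the automaton. It reaches the address $t_*$ with data close to $GK^{-1}(x)$, because $\Psi$ is the identity near $V$. By (K2), the point $K^{-1}(x)$ lies in $P_J^+$ and is fixed by $g_0$. So $GK^{-1}(x)\in F'(V_0)\subset\Int V$. Thus the orbit of $x$ reaches a point $\Sigma\kappa(x_1)$ with $x_1\in V$.

The $\mathcal Rf$-orbit of $x_1$ starts in $\Pi_+\setminus B_+$. So it visits $\Pi_+$ at least $1+\tau(\mathcal Rf)$ times. Each of these visits causes a display in $B_+$. Hence
\[
\tau(f)\ge1+\tau(\mathcal Rf)\ge1+\tau_* .
\]
Therefore $\tau_*=\infty$. Theorem~\ref{thm:map} is proved.

\section{From return maps to flows}\label{sec:flow}

\subsection{Construction}

Extend $F$ to the sphere $S^d$. Let $S$ be its mapping torus, that is, $S^d\times[-1,1]$ with $(x,1)$ identified with $(F(x),-1)$. Denote the last coordinate by $s$. We insert in the suspension flow an obstacle similar to a Cherry cell.

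Let $0\le\omega(\theta,s)\le1$ be a smooth function that equals $1$ on the disc of radius $0.8$ around the origin and vanishes outside the disc of radius $0.9$. For $|y|\le11$ put
\[
X_0=\p_s+2\omega(\theta,s)\,(\theta\p_\theta+s\p_s-y\p_y),
\]
and cut off the second term for larger $|y|$.

\begin{Lem}\label{lem:return}
If a field on $S$ is sufficiently $C^r$-close to $X_0$, then its return map to $\{s=-1\}$, restricted to $\Pi$, belongs to $\mathcal B$.
\end{Lem}

\begin{proof}
The return map is $F$ composed with the transition map from $s=-1$ to $s=1$. The transition map is a local diffeomorphism on its open domain, and it is $C^r$-close to the identity on $\Pi_\pm$. It remains to show that an orbit from $\Pi_0$ which reaches $s=1$ arrives in $Q$.

The field points outwards on the circle of radius $0.8$. So the orbit crosses $s=0$ with $|\theta|\ge0.8$. For $s\ge0$ we have $\dot s>\frac12$, and $|\theta|$ can decrease only slightly. Hence $|\theta|\ge\frac12$ on arrival. Outside the disc of radius $0.9$ the field is close to $\p_s$, so $|\theta|\le2$ on arrival.

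Finally, if $|y|\le11$ and $|y_i|\ge1$, the derivative of $|y_i|-s/4$ along $X_0$ is
\[
-2\omega|y_i|-\tfrac14(1+2\omega s)\le-\tfrac14 .
\]
It stays negative after perturbation. So $|y|\le9.5$ along the orbit.
\end{proof}

Consider the tube $R_0=\{|x-p_+|<3,\ |s|<1\}$. Every passage through it starts in $\Pi_+$ and takes bounded time. The return times are bounded from below. So Theorem~\ref{thm:map} gives two conclusions for all fields $C^r$-close to $X_0$. First, $R_0$ is totally invisible. Second, the orbits of a non-empty open set run infinitely many times along the whole length of the thinner tube $\{|x-p_+|\le2\}$. In particular, $A_M\ne\Ast$ for an open set of fields on $S$.

\subsection{Proof of Theorem~\ref{thm:main}}

Put $d_0=2d+3$. Take a smooth curve $c\colon[0,1]\to\M$ that starts in $B$ and is $\alpha/3$-dense. Take a smooth function $\phi\colon S\to[0,1]$ supported in $R_0$. Let it depend only on $s$ in the thinner tube, and let it equal $1$ there for $s=0$. By Whitney's theorem, $c\circ\phi$ can be approximated by an embedding. So we may assume that $S\subset\M$, that $S\setminus R_0\subset B$, and that every passage along the thinner tube is $\alpha/2$-dense in $\M$.

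Choose a function on $\M$ that equals the squared distance to $S$ near $S$, and whose other critical points are non-degenerate. Since $\M$ is connected, we may assume that none of them is a local minimum~\cite[Theorem 8.1]{Mil2}. Extend $X_0$ to a field that is supported in a thin tubular neighborhood of $S$ and is tangent to the levels of this function. Subtract a large multiple of its gradient. This is the required vector field.

The normal contraction at $S$ is as strong as we please, compared with the rates on $S$. We use the following form of the theorem on normally hyperbolic manifolds~\cite{Fe1,Fe2,HPS}. Every $C^{12}$-close field $X$ has an attracting invariant manifold $S_X$ that is $C^{11}$-close to $S$. A fixed neighborhood of $S$ has a $C^1$ submersion onto $S_X$, and every orbit in it is asymptotic to the orbit of its projection. The restriction of $X$ to $S_X\cong S$ is $C^{10}$-close to $X_0$. So both conclusions above apply to it.

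An orbit that does not enter this neighborhood tends to a hyperbolic singular point that is not a sink. Such orbits form a null set. Hence almost every orbit in $\M$ is asymptotic to an orbit in $S_X$ that visits $R_0$ with zero frequency. The set $S_X\setminus R_0$ is a compact subset of $B$. Therefore $\Ast(X)\subset B$.

On the other hand, a non-empty open set of points of $\M$ projects to orbits that run along the thinner tube infinitely many times. Their $\omega$-limit sets are $\alpha$-dense, and almost all of these sets lie in $A_M(X)$. Hence $A_M(X)$ is $\alpha$-dense. \qed

\end{document}
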